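# The consistency strength of New Foundations, classical and intuitionistic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Quine's set theory NF is conservative over higher-order arithmetic, so that it has exactly the consistency strength of Mac Lane set theory. The proof is a short new construction of models and does not use the Holmes–Wilshaw consistency theorem. The same construction shows that the Boolean prime ideal theorem, and hence a linear order of the universe, can be added at no cost in strength. We also prove that intuitionistic NF proves the axiom of infinity. It follows that intuitionistic and classical NF are equiconsistent.

## 1. Introduction

The axioms of NF are extensionality and stratified comprehension. The theory iNF has the same axioms and intuitionistic logic. Let $Z_\omega$ be classical higher-order arithmetic. It has sorts $\omega,\mathcal P\omega,\mathcal P^2\omega,\dots$, the Peano axioms for $0$ and successor, extensionality and full comprehension, but no choice.

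### Previous results

Specker [19] showed that NF refutes choice and proves infinity. So NF is at least as strong as $Z_\omega$, or equivalently as simple type theory with infinity. Jensen [16] proved the matching upper bound for NF with urelements.

The consistency of NF itself was proved by Holmes and Wilshaw [15]. Their construction needs a cardinal at least $\beth_{\omega_1}$. A different proof proposed by Gabbay [11] assumes a set of size $\beth_\omega$. Either assumption already yields a model of $Z_\omega$. Holmes and Wilshaw conjecture that Specker's lower bound is exact. They also leave open whether NF is consistent with the prime ideal theorem, or with a linear order of the universe.

Less was known about iNF. Whether it proves infinity, or even interprets Heyting arithmetic, is a long-standing problem [3, 9]. Beeson [2] derived infinity from an additional counting axiom. Gorbow [12] gave categorical theories equiconsistent with classical and intuitionistic versions of NF that have a primitive type-level pair. He left open both their strength and the equiconsistency of the intuitionistic versions with NF.

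### New results

For a sentence $\sigma$ of $Z_\omega$, let $\sigma^*$ be the stratified sentence saying that $\sigma$ holds of the natural numbers and their iterated power sets. Let BPI be the Boolean prime ideal theorem. Precise formulations are in §2.

**Theorem A.** For every sentence $\sigma$ of higher-order arithmetic, $\mathrm{NF}\vdash\sigma^*$ if and only if $Z_\omega\vdash\sigma$.

**Theorem B.** For every such $\sigma$, $\mathrm{NF}+\mathrm{BPI}\vdash\sigma^*$ if and only if $Z_\omega+\mathrm{BPI}\vdash\sigma$.

**Theorem C.** iNF proves infinity: the finite Frege cardinals satisfy the Peano axioms. Hence iNF interprets intuitionistic higher-order arithmetic.

**Corollary D.** Provably in first-order arithmetic, the following theories are equiconsistent:

1. $Z_\omega$, simple type theory with infinity, and Mac Lane set theory;
2. NF;
3. NF + BPI, which proves that the universe can be linearly ordered;
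4. iNF;
5. the theories $\mathrm{(I)NF(U)}_{\mathsf{Set}}$ and $\mathrm{(I)ML(U)}_{\mathsf{Cat}}$ of [12].

Moreover, NF and iNF prove the same $\Pi^0_2$ sentences.

### Sources of the ideas

Obtaining typical ambiguity from Ramsey's theorem is due to Jensen [16]. Holmes [14] saw that this works for NF if each type can serve as the power set of every lower type. From [15] we also take the idea of letting sets of fresh atoms code objects of other types. Here the coding is done in a Fraïssé-style structure that is fixed before any power sets are formed, and all supports are finite.

Deriving BPI from a Ramsey property goes back to Halpern [13] and Blass [4]. The last step of Theorem C adapts Specker's counting argument [19]. The new ingredient there is a constructive bound on the size of a full power set.

## 2. Conventions and quoted results

TST is simple type theory, with types $0,1,2,\dots$, extensionality and comprehension. The formula $\varphi^+$ is obtained from $\varphi$ by raising every type by one. Amb is the scheme $\varphi\leftrightarrow\varphi^+$ for sentences $\varphi$. We regard a sentence of TST as a sentence of NF by erasing its types.

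A *Peano system* is a set $Q$ with an element $0$ and an injection $S:Q\to Q$ that omits $0$, such that every subset containing $0$ and closed under $S$ equals $Q$. Officially, $\sigma^*$ is the TST sentence

> every Peano system $Q$ consisting of objects of type $0$ satisfies $\sigma$, with the $r$-th sort interpreted as $\mathcal P^rQ$.

In NF the Frege natural numbers form a Peano system, and any two Peano systems are isomorphic. So this is the usual translation.

In TST and NF, BPI is the sentence "every proper filter of sets of type $0$ objects extends to an ultrafilter". In NF this is the ultrafilter theorem for the universe $V$. The usual deductions of the prime ideal theorem and of the ordering principle are stratified, so they apply in NF. In $Z_\omega$, BPI is assumed at every sort. It gives propositional compactness and a linear order of each sort.

We use four known results.

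**(F1)** A sentence of TST is provable in NF if and only if it is provable in TST + Amb. This is due to Specker [20]. Crabbé [6] gave a syntactic proof.

**(F2)** Let $\mathcal K$ be a free amalgamation class of finite structures in a language with relations and set-valued functions, where substructures are closed under the functions. Let $\vec{\mathcal K}$ consist of all members of $\mathcal K$ with all possible linear orders. For $E,D\in\vec{\mathcal K}$ there is $G\in\vec{\mathcal K}$ with the following property: for each 2-colouring of the embeddings $E\to G$, there is an embedding $v:D\to G$ such that all composites $vw$, for embeddings $w:E\to D$, have the same colour.

This is a theorem of Evans, Hubička and Nešetřil [8, Theorem 1.3]. Its proof is finite combinatorics, so it is available in $Z_\omega$.

**(F3)** Provably in arithmetic, $Z_\omega$, TST + Infinity and Mac Lane set theory, which includes choice, are equiconsistent. See [18].

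**(F4)** $Z_\omega$ has a double-negation interpretation in its intuitionistic counterpart HAH, and the two prove the same $\Pi^0_2$ sentences. See [10].

Theorem A uses only (F1) and the finite Ramsey theorem.

## 3. The underlying structures

Sections 3 and 4 use no choice. They have an *ordered version*, needed only for Theorem B, in which we assume BPI.

Fix a natural number $N$. Fix sets $J_0,\dots,J_N$, each containing $\omega$, with injections
$$J_k^{<\omega}\to J_k,\qquad \mathcal P(J_i)\to J_k\quad(i<k).$$
We can take $J_k$ to be a copy of $\mathcal P^k\omega$.

**Definition.** By recursion on $k\le N$, a *$k$-structure* $M$ is a disjoint union
$$M=A(M)\sqcup B(M)\sqcup M_0\sqcup\dots\sqcup M_{k-1},$$
where each $M_i$ is an $i$-structure, together with

* a relation $R\subseteq A(M)\times B(M)$;
* for each $i<k$, a function $c:B(M_i)\to Y(M)$, where
$$M^\circ=M\setminus B(M),\qquad Y(M)=J_k\times(M^\circ)^{<\omega}.$$

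Any of the parts may be empty. If $c(b)=(j,t)$, we call $j$ the *label* of $b$ and the entries of $t$ its *parents*.

The *components* of $M$ are $M$ itself and the components of the $M_i$. Their positions are indexed by decreasing sequences of numbers. The sets $A(K)$ and $B(K)$, for components $K$, are the *sorts* of $M$, and they partition $M$. In the ordered version each sort also carries a linear order. Points of different sorts are never compared.

When a component $K$ is regarded as a structure in its own right, the labels and parents of the points of $B(K)$ are forgotten. Points of $K^\circ$ have the same labels and parents in $K$ as in $M$, and their parents lie in $K^\circ$.

An *embedding* is an injection that preserves sorts, labels and tuples of parents, and that preserves and reflects the relations $R$ and the orders. A subset is *closed* if it contains the parents of its points. The closed subsets are the substructures, and a union of closed subsets is closed.

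Two finite $k$-structures can be amalgamated over a common substructure. Take their union, disjoint outside that substructure, and add no $R$-edges. In the ordered version, extend the two orders on each sort to a linear order.

Call $M$ *rich* if:

* **(R1)** every finite subset lies in a finite closed subset;
* **(R2)** if $C$ is a substructure of a finite $k$-structure $D$, then every embedding $C\to M$ extends to an embedding $D\to M$.

**Lemma 1.** There is a rich $N$-structure whose points lie in $J_N$. Every component of a rich structure is rich. In particular, rich $k$-structures exist for all $k\le N$.

*Proof.* Let $S_0$ be the empty $N$-structure. Given $S_n$, consider all triples $(C,D,f)$ in which $D$ is a finite $N$-structure on a set of natural numbers, $C$ is a substructure of $D$, and $f:C\to S_n$ is an embedding. For each triple, adjoin a new copy of $D\setminus C$ so that $f$ extends to an embedding of $D$. Add no other edges. Call the result $S_{n+1}$.

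The union of the $S_n$ is rich. A new point is specified by $n,C,D,f$ and an element of $D$. Inductively this is a finite sequence from $J_N$, so the point can be coded in $J_N$.

In the ordered version, fix a linear order of $J_N$. It orders the triples by their codes. Put each new point immediately above the largest point of $f(C)$ in its sort that is required to lie below it. If there is none, put it below all old points of its sort. Order the new points placed at the same position first by their triples, and then as in $D$.

For the second assertion it suffices to show that $M_i$ is rich when $M$ is. If $E$ is closed in $M$, then $E\cap M_i$ is closed in $M_i$. This gives (R1).

For (R2), let $C$ be a finite substructure of $M_i$, and let $D\supseteq C$ be a finite $i$-structure with $D\cap M=C$. Choose a finite closed $E\subseteq M$ containing $C$. Replace the component $E_i$ by an amalgam $D'$ of $E_i$ and $D$ over $C$. Set $c(b)=(0,())$ for each new point $b\in B(D')$. The result is a finite $k$-structure extending $E$. An embedding of it into $M$ over $E$ restricts to the required embedding of $D$. ∎

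For a finite tuple $s$ in a rich $k$-structure $M$, let $\langle s\rangle$ be the least closed set containing its entries. Let $\operatorname{tp}_M(s)$ be the isomorphism type of $(\langle s\rangle,s)$. The notation $\operatorname{tp}_M(s;t;\dots)$ denotes the type of the concatenation, with the lengths of the tuples recorded.

We can enumerate $\langle s\rangle$ canonically by listing the entries of $s$, then their parents, and so on, omitting repetitions. So a type is canonically coded by a finite sequence of labels and numbers. Hence the set $\mathrm{Tp}_k$ of all types in rich $k$-structures injects into $J_k$. Types have two further properties.

* **(T1)** Suppose $M,M'$ are rich $k$-structures and $\operatorname{tp}_M(s)=\operatorname{tp}_{M'}(s')$. For every $t$ in $M$ there is $t'$ in $M'$ with $\operatorname{tp}_M(s;t)=\operatorname{tp}_{M'}(s';t')$. This follows from (R1) and (R2).
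* **(T2)** The type $\operatorname{tp}_M(s)$ determines the sorts of the entries and the types of all subtuples. For a subtuple lying in a component $K$, it also determines the type in $K$.

The next lemma says that the rest of $M$ induces no additional structure on $K^\circ$.

**Lemma 2 (locality).** Let $K$ be a component of a rich structure $M$. Let $s$ be a tuple in $M$, and let $s'$ enumerate $\langle s\rangle\cap K$. For tuples $t,t'$ in $K^\circ$,
$$\operatorname{tp}_K(s';t)=\operatorname{tp}_K(s';t')\quad\Longrightarrow\quad\operatorname{tp}_M(s;t)=\operatorname{tp}_M(s;t').$$

*Proof.* Put $C=\langle s\rangle$, $D=\langle t\rangle$ and $D'=\langle t'\rangle$. The sets $D,D'$ lie in $K^\circ$ and are the same whether computed in $K$ or in $M$. The hypothesis gives an isomorphism
$$(C\cap K)\cup D\to(C\cap K)\cup D'$$
of substructures of $K$ that fixes $C\cap K$ pointwise and sends $t$ to $t'$. Extend it by the identity on $C\setminus K$ to a bijection $f:C\cup D\to C\cup D'$.

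No edge or order comparison joins a point of $K$ to a point outside $K$. So $f$ preserves and reflects all edges and orders. It preserves the labels and parents of points of $C$, because $C$ is closed and is fixed pointwise. It preserves those of points of $D$, because they belong to the structure $K$. Thus $f$ is an isomorphism of substructures of $M$. ∎

## 4. Models of type theory

All structures $M$ in this section are rich. We define a family $X(M)$ of subsets of $Y(M)$, and then make it serve as the power set of $X(M_i)$ for every $i<k$.

### Sets and two surjections

A *name* in the $k$-structure $M$ is a pair $(e,s)$ with $e\subseteq J_k\times\mathrm{Tp}_k$ and $s\in M^{<\omega}$. It denotes the set
$$[e,s]_M=\{(j,t)\in Y(M):(j,\operatorname{tp}_M(s;t))\in e\}.$$
Let $X(M)$ be the family of all these sets. Thus $x\subseteq Y(M)$ lies in $X(M)$ exactly when, for some $s$, the truth of $(j,t)\in x$ depends only on $j$ and $\operatorname{tp}_M(s;t)$. The tuple $s$ may contain points of $B(M)$. Call $x$ *pure* if it has a name with empty tuple.

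Let $i<k$. Since $J_i\times\mathrm{Tp}_i$ injects into $J_i$, we can fix a surjection $\varepsilon:J_k\to\mathcal P(J_i\times\mathrm{Tp}_i)$ depending only on $i$ and $k$. Define a surjection
$$p:Y(M)\to X(M_i),\qquad p(j,t)=\begin{cases}[\varepsilon(j),t]_{M_i}&\text{if $t$ lies in }M_i,\\ \varnothing&\text{otherwise.}\end{cases}$$

For $b\in B(M_i)$ put
$$\hat b=\{(0,(a)):a\in A(M_i),\ a\mathrel Rb\}\in X(M_i).$$
By (R2), distinct points $b$ have distinct sets of neighbours. So we can define
$$q:X(M_i)\to Y(M),\qquad q(z)=\begin{cases}c(b)&\text{if }z=\hat b\text{ with }b\in B(M_i),\\ (0,())&\text{otherwise.}\end{cases}$$
This map is also surjective. Given $(j,t)\in Y(M)$, extend $\langle t\rangle$ by a new point $b$ of the sort $B(M_i)$ with $c(b)=(j,t)$, and apply (R2).

### Invariant relations

Fix $k$. Consider relations $\Phi(v_1,\dots,v_n)$ defined in every rich $k$-structure $M$. Each variable ranges over $K^{<\omega}$, $Y(K)$ or $X(K)$, where $K$ is the component at a specified position. Points count as tuples of length one.

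Every value of such a variable has a *presentation* $(e,s)$, where $s$ is a tuple in $M$ and $e$ does not involve $M$. A tuple $s$ is presented by $(0,s)$, an element of $Y(K)$ by itself, and an element of $X(K)$ by any of its names.

Call $\Phi$ *invariant* if its truth value at arguments presented by $(e_1,s_1),\dots,(e_n,s_n)$ depends only on
$$e_1,\dots,e_n\quad\text{and}\quad\operatorname{tp}_M(s_1;\dots;s_n).$$
In particular, it must not otherwise depend on $M$.

**Lemma 3.** Invariant relations are closed under negation, arbitrary disjunction and quantification. An invariant relation of a component is an invariant relation of $M$. Equality, ordinary membership between $Y(K)$ and $X(K)$, and the graphs of $p$ and $q$ are invariant.

*Proof.* Negation and disjunction are immediate. For an existential quantifier, (T1) transfers a witness presented by $(e,t)$ to one presented by $(e,t')$, and (T2) shows that it lies in the correct domain. The statement about components follows from (T2).

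Equality of tuples, equality on $Y(K)$, and membership between $Y(K)$ and $X(K)$ are invariant by definition. Equality on $X(K)$ is obtained from membership by quantification.

If $t$ lies in $M_i$, the statement $p(j,t)=[e,s]$ says $[\varepsilon(j),t]=[e,s]$. Otherwise it says that $[e,s]$ is empty. In both cases it is determined by $j$, $e$ and $\operatorname{tp}_M(t;s)$. Finally, the relations $z=\hat b$, $c(b)=y$ and $y=(0,())$ are invariant, and the graph of $q$ is first-order definable from them. ∎

**Lemma 4.** Let $\Phi(y,\bar v)$ be invariant, with $y$ ranging over $Y(K)$. For any values of $\bar v$,
$$\{y\in Y(K):\Phi(y,\bar v)\}\in X(K).$$
If those values have presentations with empty tuples, this set is pure.

*Proof.* Let $s$ concatenate the tuples in presentations of $\bar v$. The truth of $\Phi((j,t),\bar v)$ depends only on $j$ and $\operatorname{tp}_M(s;t)$. By Lemma 2 it depends only on $j$ and $\operatorname{tp}_K(s';t)$. If $s$ is empty, so is $s'$. ∎

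### Membership

Fix $i<k$, and let $p,q$ be as above. Let $W\subseteq X(M)$ consist of those members of $X(M)$ that are unions of fibres of $p$. For $x\in X(M)$ put
$$g(x)=\{y\in Y(M):q(p(y))\in x\}.$$
By Lemma 4, $g(x)\in W$. Since $qp$ is surjective, $g$ is injective. The Schröder–Bernstein construction now gives a bijection $h:X(M)\to W$:
$$H=\bigcup_{n<\omega}g^n[X(M)\setminus W],\qquad h(x)=\begin{cases}g(x)&x\in H,\\ x&x\notin H.\end{cases}$$
For $z\in X(M_i)$ and $x\in X(M)$, define
$$z\in_i x\iff z\in p[h(x)].$$
By Lemma 3, the sets $W$ and $H$, the graphs of $g$ and $h$, and the relation $\in_i$ are invariant. Call $\{z:z\in_i x\}$ the *extension* of $x$. Since $p$ is surjective and $h$ is a bijection onto $W$, we have:

**(E)** Distinct elements of $X(M)$ have distinct extensions. A set $U\subseteq X(M_i)$ is an extension if and only if $p^{-1}[U]\in X(M)$.

Let $\kappa=(k_0<\dots<k_n)$ with $k_n\le N$, and let $M$ be a rich $k_n$-structure. Put
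$$M^n=M,\qquad M^r=(M^{r+1})_{k_r}\quad(r<n).$$
Let $\mathfrak X(M,\kappa)$ be the structure whose type $r$ is $X(M^r)$, for $r\le n$, with $\in_{k_r}$ as the membership relation between types $r$ and $r+1$.

**Proposition 5.** The structure $\mathfrak X(M,\kappa)$ satisfies every axiom of TST that uses only types $\le n$. Its first-order theory depends only on $\kappa$.

*Proof.* By Lemma 3, every formula defines an invariant relation. For a sentence, this says that its truth value does not depend on $M$.

Extensionality follows from (E). For comprehension, let $r<n$ and
$$U=\{z\in X(M^r):\mathfrak X(M,\kappa)\models\varphi(z,\bar v)\}.$$
The parameters and quantifiers of $\varphi$ may have any types $\le n$. Consider $p:Y(M^{r+1})\to X(M^r)$. The relation $\varphi(p(y),\bar v)$ is invariant. By Lemma 4 with $K=M^{r+1}$, we have $p^{-1}[U]\in X(M^{r+1})$. By (E), $U$ is the extension of an object of type $r+1$. ∎

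**Proposition 6.** Suppose $n\ge3$ and all types in $\sigma^*$ are at most $n$. If $\mathfrak X(M,\kappa)\models\sigma^*$, then $\sigma$ holds.

*Proof.* We first show that every set $U$ of pure elements of $X(M^r)$, for $r<n$, is the extension of a pure element. The condition $p(y)\in U$ is a disjunction of invariant conditions of the form $p(y)=[e,()]$. By Lemma 4, $w=p^{-1}[U]$ is a pure member of $W$. The relation $y\in h^{-1}(w)$ is invariant in $y$ and $w$, so $h^{-1}(w)$ is also pure. Its extension is $U$.

We can therefore define injections $\iota_r:\mathcal P^r\omega\to X(M^r)$ with pure values. Put $\iota_0(m)=\{(m,())\}$, and let $\iota_{r+1}(a)$ be the element with extension $\iota_r[a]$. These maps preserve and reflect membership. By extensionality, an object of type $r+1$ lies in the range of $\iota_{r+1}$ exactly when all its members lie in the range of $\iota_r$.

Regard the successor relation on $\omega$ as an element of $\mathcal P^3\omega$, using Kuratowski pairs. Its image under $\iota_3$ makes $\iota_1(\omega)$ a Peano system in $\mathfrak X(M,\kappa)$. By the preceding paragraph, the $\iota_r$ identify the iterated power sets of this system, as computed in $\mathfrak X(M,\kappa)$, with the sets $\mathcal P^r\omega$. The system satisfies $\sigma$, so $\sigma$ holds. ∎

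## 5. Proof of Theorem A

For each fixed $N$, sections 3 and 4 can be carried out in $Z_\omega$. We need only structures whose points lie in $J_N$. Tuples, types and elements of $Y(K)$ are then coded in $J_N$, while names and elements of $X(K)$ are coded in $\mathcal PJ_N$. The infinite recursions, which define $S_n$ and $g^n$, are on $\omega$ and stay within a fixed sort. Each $\mathfrak X(M,\kappa)$ is a set structure, so it has a satisfaction relation. The whole argument uses finitely many sorts, and its formal proof is obtained primitive recursively from $N$ and $\sigma$.

Suppose $\mathrm{NF}\vdash\sigma^*$. By (F1) there are $n\ge3$ and a finite set $\Sigma$ of sentences with types $\le n$ such that $\sigma^*$ has a proof, using only types $\le n+1$, from TST and the sentences $\varphi\leftrightarrow\varphi^+$ for $\varphi\in\Sigma$.

By the finite Ramsey theorem, choose $N$ so that every colouring of the $(n+1)$-element subsets of $\{0,\dots,N\}$ with $2^{|\Sigma|}$ colours has a homogeneous set of size $n+2$.

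Now argue in $Z_\omega$. Colour an $(n+1)$-element set $\kappa$ by
$$\{\varphi\in\Sigma:\mathfrak X(M,\kappa)\models\varphi\},$$
where $M$ is any rich $(\max\kappa)$-structure. This is well defined by Lemma 1 and Proposition 5. Let $k_0<\dots<k_{n+1}$ be homogeneous. Take a rich $k_{n+1}$-structure $M$, and put $\mathfrak X=\mathfrak X(M,(k_0,\dots,k_{n+1}))$.

The types $0,\dots,n$ of $\mathfrak X$ form the structure $\mathfrak X(M_{k_n},(k_0,\dots,k_n))$. The types $1,\dots,n+1$ form the structure $\mathfrak X(M,(k_1,\dots,k_{n+1}))$. By homogeneity, $\mathfrak X\models\varphi\leftrightarrow\varphi^+$ for all $\varphi\in\Sigma$. Hence $\mathfrak X\models\sigma^*$, and Proposition 6 gives $\sigma$. We have shown that $Z_\omega\vdash\sigma$.

Conversely, stratified comprehension proves each axiom of $Z_\omega$ for any Peano system. So $Z_\omega\vdash\sigma$ implies $\mathrm{NF}\vdash\sigma^*$. ∎

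## 6. The prime ideal theorem

In this section we work in $Z_\omega+\mathrm{BPI}$ and use the ordered version of the construction. An embedding is *over $C$* if it fixes $C$ pointwise. We need the Ramsey property over a finite set of constants; compare [5].

**Lemma 7.** Let $M$ be a rich ordered $k$-structure. Let $C\subseteq D$ and $E_1,\dots,E_m$ be finite closed subsets of $M$ with $C\subseteq E_l\subseteq D$. For each $l$, let $\chi_l$ be a 2-colouring of the embeddings $E_l\to M$ over $C$. Then there is an embedding $f:D\to M$ over $C$ such that, for each $l$, the colour $\chi_l(fw)$ is the same for all embeddings $w:E_l\to D$ over $C$.

*Proof.* Consider the finite unordered $k$-structures that use only those labels and lengths of parent tuples that occur in $D$. Represent sorts and labels by unary predicates, and each position in a parent tuple by a unary function with singleton or empty values. These structures form a free amalgamation class in a finite language, so (F2) applies.

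Fix an order of the sorts. It turns each finite ordered $k$-structure into a totally ordered structure without changing the embeddings. In a witness supplied by (F2), we may forget all comparisons between different sorts. It remains a witness, since a colouring of the embeddings that preserve order within sorts restricts to a colouring of those that preserve the total order.

Applying this successively to $E_1,\dots,E_m$ gives a finite ordered $k$-structure $G$ with the following property. Given a 2-colouring of the embeddings $E_l\to G$ for each $l$, there is an embedding $v:D\to G$ such that, for each $l$, all composites $vw$ with $w:E_l\to D$ have the same colour.

For each of the finitely many embeddings $a:C\to G$, use (R2) to choose an embedding $\rho_a:G\to M$ with $\rho_a a=\mathrm{id}_C$. Colour $u:E_l\to G$ by $\chi_l(\rho_{u|C}\,u)$. Obtain $v$ as above, and put $f=\rho_{v|C}\,v$.

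Then $f$ is over $C$. If $w:E_l\to D$ is over $C$, then $(vw)|C=v|C$. So $\chi_l(fw)$ is the colour of $vw$, which does not depend on $w$. ∎

**Proposition 8.** In the ordered version, $\mathfrak X(M,\kappa)\models\mathrm{BPI}$ whenever $\kappa$ has at least three terms.

*Proof.* BPI uses only the types $0,1,2$, so we may assume that $\kappa$ has exactly three terms. The set $\mathbb B=X(M^1)$ is a Boolean algebra under the operations defined from membership. The graphs of these operations are invariant.

Let $F\subseteq\mathbb B$ be a proper filter that is the extension of some $x\in X(M)$. Let $s$ enumerate a finite closed set $C\subseteq M$ containing the tuple of a name for $x$. We seek an ultrafilter $U\supseteq F$ on $\mathbb B$ such that, for all names $(e,t)$ and $(e,t')$ in $M^1$,
$$\operatorname{tp}_M(s;t)=\operatorname{tp}_M(s;t')\quad\Longrightarrow\quad\big([e,t]\in U\leftrightarrow[e,t']\in U\big).\tag{1}$$
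For such a $U$, the truth of $p(j,t)\in U$ depends only on $j$ and $\operatorname{tp}_M(s;t)$. By (E), $U$ is then the extension of an object of type $2$, as required.

By propositional compactness it suffices to solve the following finite problem. We are given a finite subalgebra $\mathbb B_0$ and finitely many pairs $(e_l,t_l),(e_l,t_l')$ that name elements of $\mathbb B_0$ and satisfy the hypothesis of (1). We must find an ultrafilter on $\mathbb B_0$ that contains $F\cap\mathbb B_0$ and satisfies these instances of (1).

Take any ultrafilter $U^*\supseteq F$ on $\mathbb B$. Let $D\subseteq M$ be a finite closed set containing $C$, all the $t_l$ and $t'_l$, and the tuple of a name for each element of $\mathbb B_0$. Put $E_l=C\cup\langle t_l\rangle$. Colour an embedding $u:E_l\to M$ over $C$ according to whether $[e_l,u(t_l)]\in U^*$. Let $f$ be given by Lemma 7.

Besides the inclusion of $E_l$ in $D$, there is an embedding $E_l\to D$ over $C$ that sends $t_l$ to $t_l'$. Therefore
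$$[e_l,f(t_l)]\in U^*\iff[e_l,f(t'_l)]\in U^*.$$
The map $f$ preserves types over $s$. By invariance, the assignment $[e,t]\mapsto[e,f(t)]$, for $t$ in $D$, gives a well-defined Boolean homomorphism $\mathbb B_0\to\mathbb B$ that maps $F\cap\mathbb B_0$ into $F$. The inverse image of $U^*$ solves the finite problem. ∎

*Proof of Theorem B.* Suppose $\mathrm{NF}\vdash\mathrm{BPI}\to\sigma^*$. Repeat §5 for this sentence, working in $Z_\omega+\mathrm{BPI}$ with ordered structures. The resulting structure satisfies $\mathrm{BPI}\to\sigma^*$, and it satisfies BPI by Proposition 8. Proposition 6 gives $\sigma$.

The converse holds because NF + BPI proves the prime ideal theorem for all Boolean algebras. ∎

## 7. Intuitionistic NF proves infinity

This section is independent of §§3–6. All reasoning in it is intuitionistic.

### The setting

We use intuitionistic higher-order logic without infinity or choice, that is, the internal logic of an elementary topos. It is interpreted in intuitionistic TST in the usual way: singletons copy a set into any higher type, and Kuratowski pairs then give products, relations and functions. See [3, 7] for these codings. Write $\Omega=\mathcal P(1)$ for the set of truth values.

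Let $T_r$ be the set of all objects of type $r$, so that $T_{r+1}=\mathcal PT_r$. If $\theta(X)$ is a higher-order sentence about a bare set $X$, then $\theta(T_{r+1})$ is obtained from $\theta(T_r)$ by raising all types. After types are erased, they are the same formula. So in proving a theorem of iNF we may use
$$\theta(T_r)\leftrightarrow\theta(T_{r+1}).\tag{2}$$

A set is *finite* if it is generated from $\varnothing$ by adjoining elements not already present. We use the following standard facts [1, 3; 17, D5.4].

* Finite sets have decidable equality. They are closed under sums, products, function sets, decidable subsets and quotients by decidable equivalence relations.
* Quantification over a finite set preserves decidability. The sizes of finite sets are decidably comparable, and the pigeonhole principle holds.
* Choice holds for finite index sets. For finite $F$, $\forall i\in F\,\neg\neg\varphi(i)$ implies $\neg\neg\forall i\in F\,\varphi(i)$.

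We use finite sets themselves as numbers, writing $m\le n$ when $m$ injects into $n$. Thus $2^n$ is the finite set of decidable subsets of $n$. The numbers $0,\dots,n$ are represented by the initial segments of a decidable linear ordering of $n$. Each arithmetic operation raises types by a fixed amount, and every induction on numbers below is bounded by a given finite set. No infinite set of numbers is presupposed.

### Bounding a power set

A function $f$ with finite domain has a *collision*, written $\operatorname{Coll}(f)$, if $f(i)=f(j)$ for some $i\ne j$. For an arbitrary set $X$ and a finite $n$, define
$$X\prec n\iff\text{every }f:n\to X\text{ has a collision},\qquad X\preceq n\iff X\prec n+1.$$
These relations persist when $n$ increases, and they pass to sets that inject into $X$. They do not require $X$ to be finite or to have decidable equality.

**Lemma 9.**

(a) If $\mathcal PX\prec2^n$, then $X\prec n$.

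(b) If $Z\preceq c$ and $k$ is finite, then $Z^k\preceq c^k$.

*Proof.* (a) Let $f:n\to X$. There are distinct decidable $D,D'\subseteq n$ with $f[D]=f[D']$. By symmetry, suppose $i\in D\setminus D'$. Then $f(i)=f(j)$ for some $j\in D'$, and this is a collision.

(b) Let $F$ be finite and $f:F\to Z$. There is a decidable partition of $F$ into at most $c$ classes, on each of which $f$ is constant. To find it, start with the partition into singletons. While there are more than $c$ classes, two of them have the same $f$-value and can be merged.

Now let $f:F\to Z^k$ with $F>c^k$. Choose such a partition for each of the $k$ coordinates. By the pigeonhole principle, two distinct elements of $F$ lie in the same class of every partition. They give a collision. ∎

**Lemma 10.** If $X\preceq m$ and $\mathcal P\Omega\preceq c$, then
$$\mathcal PX\preceq 2^{\,c^{m+1}}.$$

*Proof.* Put $d=c^{m+1}$. We first bound the chains in $\mathcal PX$ and then use distributivity.

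*Step 1: every chain $A_0\subseteq\dots\subseteq A_d$ in $\mathcal PX$ has two equal terms.*

For $A\subseteq X$ and $k\le m+1$, define
$$s_k(A)=\{q\in\Omega:\ \forall f:k\to A\ \big((\operatorname{Coll}(f)\to q)\to q\big)\}.$$
So $q\in s_k(A)$ says that $A$ has fewer than $k$ elements when $q$ is used in place of falsity, as in Friedman's translation [10].

Suppose that $A\subseteq B\subseteq X$ and that $s_k(A)=s_k(B)$ for all $k\le m$. We claim that $A=B$. Let $b\in B$, and let $q$ be the truth value of $b\in A$. We show by downward induction on $k$ that $q\in s_k(B)$.

For $k=m+1$ this follows from $X\preceq m$. Suppose $q\in s_{k+1}(B)$. Let $f:k\to A$, and assume $\operatorname{Coll}(f)\to q$. Extend $f$ by the value $b$ to $f':k+1\to B$. A collision of $f'$ is either a collision of $f$ or an equation $b=f(i)$. Each implies $q$. Since $q\in s_{k+1}(B)$, we obtain $q$. This shows that $q\in s_k(A)=s_k(B)$.

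Thus $q\in s_0(B)$. The empty function has no collision, so $q$ holds. That is, $b\in A$, which proves the claim.

By Lemma 9(b), $(\mathcal P\Omega)^{m+1}\preceq d$. So two terms of the given chain have the same sequence $(s_0,\dots,s_m)$. By the claim they are equal.

*Step 2: every family $(A_i)_{i\in F}$ in $\mathcal PX$, with $F$ finite and $F>2^d$, has a collision.*

Let $L$ be the finite distributive lattice of decidable upward closed subsets of $2^F$. Define
$$\lambda:L\to\mathcal PX,\qquad\lambda(U)=\bigcup_{D\in U}\ \bigcap_{i\in D}A_i,$$
where the empty intersection is $X$. This map preserves binary joins and meets. It sends $U_i=\{D:i\in D\}$ to $A_i$.

Suppose that $\lambda$ factors through a quotient $L'$ of $L$ by a decidable congruence, and that $L'>2^d$. A finite distributive lattice with $j$ join-irreducible elements has at most $2^j$ elements and has a strict chain of $j+1$ elements. So $L'$ has a strict chain of $d+1$ elements. By Step 1 there are $a<b$ in $L'$ with the same image $Z\subseteq X$.

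The relation
$$x\sim y\iff x\wedge a=y\wedge a\ \text{ and }\ x\vee b=y\vee b$$
is a decidable congruence on $L'$ that identifies $a$ with $b$. If $x\sim y$, then the images of $x$ and $y$ have the same intersection with $Z$ and the same union with $Z$. Hence these images are equal. So $\lambda$ factors through a strictly smaller finite quotient.

By induction on the size of the quotient, $\lambda$ factors through one with at most $2^d$ elements. In that quotient $U_i$ and $U_j$ are identified for some $i\ne j$. Then $A_i=A_j$. ∎

### Maximal finite subsets

A finite set $D\subseteq Z$ is *maximal* if $\forall z\in Z\ \neg\neg(z\in D)$. Let $\operatorname{Max}(Z)$ say that $Z$ has a maximal finite subset.

**Lemma 11.** If $D$ is a maximal finite subset of $\mathcal P\mathcal PX$, then $\neg\neg(X\preceq D)$.

*Proof.* For $k\le D$ let
$$K_k=\{\operatorname{ran}f: f:k\to X\}\in\mathcal P\mathcal PX.$$
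This is a finite family and the goal is doubly negated, so we may assume that every $K_k$ lies in $D$. Then $K_k=K_l$ for some $k<l\le D$.

Every $f:l\to X$ now has the same range as some $g:k\to X$. By finite choice, $f=ge$ for some $e:l\to k$. The map $e$ has a collision, so $f$ has one. Hence $X\prec l$, and so $X\preceq D$. ∎

**Lemma 12.** If $\neg\operatorname{Max}(Z)$, then there is a Peano system.

*Proof.* Let $I$ be the set of equinumerosity classes of finite subsets of $Z$. Write $n\lessdot n'$ if a member of $n'$ is obtained by adjoining one new element to a member of $n$. This is a partial injection on $I$, and the class of $\varnothing$ is not one of its values. No finite subset of $Z$ is maximal, so
$$\forall n\in I\ \neg\neg\exists n'\ (n\lessdot n').$$

Let $W$ be the set of all $A\subseteq I$ such that $\neg\neg(n\in A)$ implies $n\in A$ for every $n\in I$. Define $S:W\to W$ by
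$$S(A)=\{n'\in I:\neg\neg\exists n\in A\ (n\lessdot n')\}.$$
Suppose $S(A)=S(A')$ and $n\in A$. If $n\lessdot n'$, then $n'\in S(A')$, and the injectivity of $\lessdot$ gives $\neg\neg(n\in A')$. Since $\neg\neg\exists n'\,(n\lessdot n')$, we have $\neg\neg(n\in A')$ outright, and so $n\in A'$. By symmetry $A=A'$.

Thus $S$ is injective. The element $I\in W$ is not in its range, because $I$ contains the class of $\varnothing$. The least subset of $W$ that contains $I$ and is closed under $S$ is a Peano system. ∎

### Proof of Theorem C

Say that $X$ has *size* $n$ if $X\preceq n$ and $\neg(X\prec n)$. In that case $X\preceq n'$ implies $n\le n'$. So a size, if it exists, is unique up to equinumerosity.

Define $\ell(0)=0$, and $\ell(n)=1+\ell(\lfloor\log_2n\rfloor)$ for $n\ge1$. This recursion stays within the numbers $\le n$. The function $\ell$ is monotone, and $\ell(2^n)=\ell(n)+1$. For $a=0,1,2,3$, let $\theta_a(X)$ be the sentence

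> there is a finite $n\subseteq\mathcal P\mathcal PX$ such that $X$ has size $n$ and $\ell(n)\equiv a\pmod4$.

Assume $\operatorname{Max}(T_0)$. We shall derive a contradiction, so we may remove double negations from the statements we obtain.

By (2), $T_5$ and $T_6$ have maximal finite subsets $D$ and $D'$. By Lemma 11 we may assume that $T_3\preceq D$ and $T_4\preceq D'$. We may also assume excluded middle for the finite families of propositions $T_3\prec n$ for $n\le D$, and $T_4\prec n$ for $n\le D'$. Since $X\prec0$ is always false, $T_3$ has a size $m\le D$ and $T_4$ has a size $m'\le D'$.

If $m'<2^m$, then $\mathcal PT_3\prec2^m$, and Lemma 9(a) gives $T_3\prec m$. This is false, so $2^m\le m'$.

The set $T_1$ is inhabited. So $\Omega$ injects into $T_2$, and $\mathcal P\Omega$ injects into $T_3$. Hence $\mathcal P\Omega\preceq m$. Lemma 10 and the elementary inequality $m^{m+1}\le2^{2^m}$ now give
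$$2^m\ \le\ m'\ \le\ 2^{\,m^{m+1}}\ \le\ 2^{2^{2^m}}.$$
Therefore
$$\ell(m)+1\le\ell(m')\le\ell(m)+3.\tag{3}$$

Let $a$ be the residue of $\ell(m)$ modulo $4$. Then $\theta_a(T_3)$ holds, so $\theta_a(T_4)$ holds by (2). By uniqueness of size, $\ell(m')\equiv\ell(m)\pmod4$. This contradicts (3).

We have proved $\neg\operatorname{Max}(T_0)$. By Lemma 12, after erasing types, iNF proves that there is a Peano system $Q$.

By the usual inductions, $Q$ has decidable equality and every finite set is equinumerous with a segment $\{i\in Q:i<n\}$. That segment can be enlarged by adjoining $n$. So every finite Frege cardinal has an inhabited successor. Successor is then injective and omits zero, so the finite Frege cardinals form a Peano system. Stratified comprehension for its iterated power sets gives the axioms of HAH. ∎

## 8. Proof of Corollary D

Mac Lane set theory includes choice, so it interprets $Z_\omega+\mathrm{BPI}$. By (F3) and Theorem B, applied to a contradictory sentence,
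$$\operatorname{Con}(Z_\omega)\Rightarrow\operatorname{Con}(Z_\omega+\mathrm{BPI})\Rightarrow\operatorname{Con}(\mathrm{NF}+\mathrm{BPI})\Rightarrow\operatorname{Con}(\mathrm{NF})\Rightarrow\operatorname{Con}(\mathrm{iNF}).$$
Theorem C and (F4) give $\operatorname{Con}(\mathrm{iNF})\Rightarrow\operatorname{Con}(Z_\omega)$. Our reductions are explicit transformations of proofs, so these implications are provable in first-order arithmetic.

Each of the four theories $\mathrm{(I)NF(U)}_{\mathsf{Set}}$ is interpretable in NF, using Quine's type-level pair. In each of them, $x\mapsto\langle x,\varnothing\rangle$ is an injection of $V$ into itself that omits $\langle\varnothing,V\rangle$. So each has a Peano system and interprets HAH.

Gorbow [12] proves that each theory $\mathrm{(I)ML(U)}_{\mathsf{Cat}}$ interprets the corresponding set theory and is interpretable in its predicative class extension. These extensions are all interpretable in the predicative class extension of NF, which is conservative over NF. This completes the list of equiconsistencies.

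Finally, a $\Pi^0_2$ sentence provable in NF is provable in $Z_\omega$ by Theorem A, in HAH by (F4), and in iNF by Theorem C. The converse holds because iNF is a subtheory of NF. ∎

## References

1. O. Acuña-Ortega and F. E. J. Linton, *Finiteness and decidability I*, in Applications of Sheaves, Lecture Notes in Math. 753 (1979), 80–100.
2. M. Beeson, *The Church numbers in NF set theory*, arXiv:2108.09270.
3. M. Beeson, *Finite sets, mappings, cardinals, and arithmetic in intuitionistic New Foundations*, Z. Math. Logik Grundlagen Math. 72 (2026), 247–320; arXiv:2104.00506.
4. A. Blass, *Prime ideals yield almost maximal ideals*, Fund. Math. 127 (1987), 57–66.
5. M. Bodirsky, M. Pinsker and T. Tsankov, *Decidability of definability*, J. Symbolic Logic 78 (2013), 1036–1054.
6. M. Crabbé, *Ambiguity and stratification*, Fund. Math. 101 (1978), 11–17.
7. D. Dzierzgowski, *Finite sets and natural numbers in intuitionistic TT*, Notre Dame J. Formal Logic 37 (1996), 585–601.
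8. D. M. Evans, J. Hubička and J. Nešetřil, *Ramsey properties and extending partial automorphisms for classes of finite structures*, Fund. Math. 253 (2021), 121–153; arXiv:1705.02379.
9. T. Forster, *Notes on constructive NF*, manuscript, 2025.
10. H. Friedman, *Classically and intuitionistically provably recursive functions*, in Higher Set Theory, Lecture Notes in Math. 669 (1978), 21–27.
11. M. J. Gabbay, *Consistency of Quine's New Foundations*, arXiv:1406.4060.
12. P. Gorbow, *Categorical New Foundations*, arXiv:1705.05021.
13. J. D. Halpern, *The independence of the axiom of choice from the Boolean prime ideal theorem*, Fund. Math. 55 (1964), 57–66.
14. M. R. Holmes, *The equivalence of NF-style set theories with "tangled" type theories; the construction of ω-models of predicative NF (and more)*, J. Symbolic Logic 60 (1995), 178–190.
15. M. R. Holmes and S. Wilshaw, *New Foundations is consistent*, arXiv:1503.01406.
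16. R. B. Jensen, *On the consistency of a slight (?) modification of Quine's New Foundations*, Synthese 19 (1968–69), 250–263.
17. P. T. Johnstone, *Sketches of an Elephant*, Oxford University Press, 2002.
18. A. R. D. Mathias, *The strength of Mac Lane set theory*, Ann. Pure Appl. Logic 110 (2001), 107–234.
19. E. Specker, *The axiom of choice in Quine's New Foundations for Mathematical Logic*, Proc. Nat. Acad. Sci. USA 39 (1953), 972–975.
20. E. Specker, *Typical ambiguity*, in Logic, Methodology and Philosophy of Science, Stanford University Press, 1962, 116–124.
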